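\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,dsfont,hyperref}
\usepackage[a4paper,margin=2cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathds{R}}
\newcommand{\N}{\mathds{N}}
\newcommand{\one}{\mathds{1}}
\newcommand{\Pinv}{\mathcal{P}_{\rm inv}}
\newcommand{\Pexp}{\mathcal{P}_{\rm exp}}
\newcommand{\Ent}{\mathcal{H}}
\newcommand{\K}{\mathds{K}}

\title[Phase separation and coarsening]{Phase separation and the Lifshitz--Slyozov bound for infinite systems of jumping particles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Point particles of two types perform random jumps in $\R^d$, $d\ge 2$, and particles of different types repel each other. We start the infinite system from a homogeneous mixture of high density, for instance a Poisson state, and prove that it separates into domains whose size tends to infinity. We then prove one half of the Lifshitz--Slyozov law for this process: its excess free energy per unit volume satisfies $\int_0^T h(t)^2dt\ge cT^{1/3}$, and $h(t)\ge ct^{-1/3}$ on a set of times of positive lower logarithmic density. The same bounds hold for the Kawasaki dynamics of the Ising model in every dimension $d\geq 2$ and at every subcritical temperature. The interaction and the temperature are fixed, and no scaling limit is taken.
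\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A homogeneous mixture placed in conditions of phase coexistence breaks up into domains, and these domains grow. If the dynamics conserves the number of particles of each type, their size is expected to be of order $t^{1/3}$. The free energy in excess of its equilibrium value should be carried by the interfaces, and hence decay like $t^{-1/3}$. This is the law of Lifshitz and Slyozov \cite{LS}. For stochastic particle models it rests on scaling arguments and simulations, see \cite{Huse,Bray,Spohn}. Kohn and Otto \cite{KO} proved one half of it for the deterministic Cahn--Hilliard equation: on time average, the energy cannot decay faster than $t^{-1/3}$. The rigorous results on microscopic conservative dynamics concern other questions, such as stationary states \cite{Holley,Georgii}, the diffusive time scale \cite{Rez}, the mean-field limit \cite{GL}, or the spectral gap in a finite box \cite{CCM}.

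Kozitsky and R\"ockner \cite{KR} constructed a Markov process for infinitely many particles in $\R^d$ that jump and repel each other. They observed that the two-type version of their model, introduced in \cite{BK}, can have several equilibrium states, and that this should be visible in the dynamics. The two-type process was then constructed in \cite{KR2}. These works concern existence and uniqueness, and leave the long-time behaviour open.

In this paper we show how phase coexistence affects that process. Its generator is
\begin{equation}\label{L}
(LG)(\gamma)=\sum_{x\in\gamma}\int_{\R^d}a(\xi)\,e^{-E(x+\xi,\gamma\setminus x)}\big[G(\gamma\setminus x\cup(x+\xi))-G(\gamma)\big]d\xi ,
\end{equation}
where $a$ is a jump kernel and $E(y,\gamma)$ is the repulsion exerted on $y$ by the particles of the other type. The reversible states are those of the Widom--Rowlinson model with a soft potential, which demixes at high density \cite{Ruelle,GH}.

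We start from a well-mixed state. Let $R(t)$ be the size of the domains at time $t$, and let $h(t)$ be the excess free energy per unit volume. Our principal result, Theorem \ref{main}, states that $R(t)\to\infty$ and that
\begin{equation}\label{intro}
\frac{c}{h(t)}\le R(t)\le C\Big(1+\int_0^t\sqrt{h(s)/s}\,ds\Big).
\end{equation}
It follows that $h$ cannot decay faster than $t^{-1/3}$, in the sense of Kohn and Otto. In particular, if $h(t)=t^{-\alpha+o(1)}$, then $\alpha\le 1/3$. Theorem \ref{ising} gives the same bound for the Kawasaki dynamics of the Ising model in the whole coexistence region. To our knowledge, a bound with the Lifshitz--Slyozov exponent has not been proved before for a microscopic stochastic dynamics at fixed positive temperature. We do not prove the opposite bound; the limitations of the result are listed in Sect.~\ref{strategy}.

Sect.~2 introduces the states and the free energy, and Sect.~3 contains the results. In Sect.~4 we construct the process, bound the transport of particles by the dissipated free energy, and identify the limit points. In Sect.~5 we show that a state which is mixed on the scale $\ell$ has excess free energy at least of order $1/\ell$. The two estimates are combined in Sect.~6.

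\section*{Notations and notions}

\subsection*{Sets and spaces}
\begin{itemize}
\item A particle is a point of $X=\R^d\times\{+,-\}$, that is, a position and a type. Translations $x\mapsto x+\xi$ keep the type. For $\Lambda\subset\R^d$, we write $x\in\Lambda$ if the position of $x$ lies in $\Lambda$.
\item $\Gamma$ is the space of locally finite configurations in $X$, and $\tau_u$, $u\in \R^d$, are its translations. By $\gamma_\Lambda$ we denote the part of $\gamma$ in $\Lambda$.
\item $\Lambda_\ell=[0,\ell)^d$, where $\ell\in\N$. A \emph{cell} is a cube $k+\Lambda_1$ with $k\in\mathds{Z}^d$.
\end{itemize}

\subsection*{Functions and measures}
\begin{itemize}
\item $N^\pm_\Lambda$ is the number of particles of type $\pm$ in $\Lambda$. We set $N_\Lambda=N^+_\Lambda+N^-_\Lambda$ and $m_\Lambda=N^+_\Lambda-N^-_\Lambda$.
\item A measurable function $G$ on $\Gamma$ is \emph{local} if it depends only on $\gamma_\Delta$ for some bounded $\Delta$. It is \emph{tame} if, in addition, $|G|\le C(1+N_\Delta)$.
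\item $\nu(G)$ is the integral of $G$, and $\nu_\Lambda$ is the law of $\gamma_\Lambda$ under $\nu$. By $\pi_\Lambda$ we denote the Poisson measure in $\Lambda$ with unit intensity for each type.
\item $\Ent(\cdot|\cdot)$ is the relative entropy. The letters $c$, $C$ denote positive constants which may change from line to line.
\end{itemize}

\section{Preliminaries}

\subsection{The states}

Let $\Pinv$ be the set of translation-invariant probability measures on $\Gamma$ with finite densities $\varrho_\pm(\nu)=\nu(N^\pm_{\Lambda_1})$. As in \cite{KR}, $\Pexp$ is the set of sub-Poissonian states. These are the states whose correlation functions satisfy $k^{(n)}\le\varkappa^n$ for some $\varkappa$ and all $n$.

For $\nu\in\Pinv$, we measure the separation of the types on the scale $\ell$ by
\[
M_\ell(\nu)=\ell^{-d}\,\nu(|m_{\Lambda_\ell}|).
\]
The triangle inequality gives $M_{k\ell}\le M_\ell$ for $k\in\N$. By the mean ergodic theorem, $M_\infty=\lim_{\ell}M_\ell$ exists. Thus
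\begin{equation}\label{Minf}
M_\ell(\nu)\ge M_\infty(\nu),\qquad\text{and}\qquad M_\infty(\nu)=|\varrho_+(\nu)-\varrho_-(\nu)|\quad\text{if $\nu$ is ergodic}.
\end{equation}

\subsection{The free energy}

The potential $\phi:\R^d\to[0,\infty)$ is even, bounded and measurable. We assume that, for some $r$ and $\phi_0>0$,
\begin{equation}\label{phi}
\phi(u)=0\ \text{ for } |u|\ge r,\qquad \phi(u)\ge\phi_0\ \text{ for } |u|\le 2\sqrt d .
\end{equation}
The value $2\sqrt d$ only fixes the unit of length. Two particles at $u$ and $v$ have the energy $\phi(u-v)$ if their types differ, and zero energy otherwise. Let $U(\gamma)$ be the total energy of a finite configuration, and let $E(x,\gamma)$ be the energy of interaction of $x$ with $\gamma$. For bounded $\Lambda$, set
\[
F_\Lambda(\nu)=\Ent(\nu_\Lambda|\pi_\Lambda)+\nu_\Lambda(U).
\]
This functional is nonnegative, convex, and lower semicontinuous in total variation. It is superadditive in $\Lambda$, because $\pi$ is a product measure and $\phi\ge0$. Hence each $\nu\in\Pinv$ has the specific free energy
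\begin{equation}\label{f}
f(\nu)=\lim_{\ell\to\infty}\ell^{-d}F_{\Lambda_\ell}(\nu)=\sup_\ell\ell^{-d}F_{\Lambda_\ell}(\nu).
\end{equation}
Let $f_{\rm eq}(\varrho_+,\varrho_-)$ be the infimum of $f$ over the states with the given densities. The \emph{excess free energy} of $\nu$ is
\[
h(\nu)=f(\nu)-f_{\rm eq}(\varrho_+(\nu),\varrho_-(\nu))\ge0 .
\]

We shall use the entropy inequality $\nu(G)\le\Ent(\nu|\mu)+\log\mu(e^G)$. Suppose that $f(\nu_k)$ is bounded. Then, for each $\Lambda$, the densities $d\nu_{k,\Lambda}/d\pi_\Lambda$ are uniformly integrable, and by the entropy inequality $N_\Lambda$ is uniformly integrable under the $\nu_k$. Hence a subsequence converges on all tame functions to some $\nu\in\Pinv$. Limit points are always understood in this sense.

\subsection{Gibbs states}

For activities $z=(z_+,z_-)\in[0,\infty)^2$, define
\[
\mu^z_\Lambda=\frac1{Z^z_\Lambda}\,z_+^{N^+_\Lambda}z_-^{N^-_\Lambda}e^{-U}\pi_\Lambda,\qquad
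h_z(\nu)=\limsup_{\ell\to\infty}\ell^{-d}\,\Ent(\nu_{\Lambda_\ell}|\mu^z_{\Lambda_\ell}).
\]
Since $Z^z_\Lambda$ is submultiplicative, $\ell^{-d}\log Z^z_{\Lambda_\ell}$ converges to its infimum $p(z)$. For positive $z_\pm$, the function $p$ is convex in $\log z_\pm$, hence continuous, and
\begin{equation}\label{hz}
0\le h_z(\nu)=f(\nu)-\varrho_+(\nu)\log z_+-\varrho_-(\nu)\log z_-+p(z).
\end{equation}
A state $\nu$ is a \emph{Gibbs state} with activities $z$ if, for both types $\sigma$ and all measurable $\psi\ge0$,
\begin{equation}\label{GNZ}
\int\sum_{x\in\gamma}^{\sigma}\psi(x,\gamma\setminus x)\,\nu(d\gamma)=z_\sigma\int\!\!\int^{\sigma} e^{-E(x,\gamma)}\psi(x,\gamma)\,dx\,\nu(d\gamma).
\end{equation}
The superscript $\sigma$ restricts a sum or an integral to particles of type $\sigma$. Equation \eqref{GNZ} is equivalent to the Dobrushin--Lanford--Ruelle equations \cite{NZ}. It implies that $\varrho_\sigma(\nu)\le z_\sigma$.

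\begin{lemma}\label{hzero}
If $\nu\in\Pinv$ is a Gibbs state with activities $z$, then $h_z(\nu)=0$.
\end{lemma}
\begin{proof}
Let $\Lambda'$ be the set of points of $\Lambda$ at distance at least $r$ from its complement. With any boundary condition, the partition function in $\Lambda$ is at least $e^{-2|\Lambda\setminus\Lambda'|}Z^z_{\Lambda'}$, as one sees by leaving $\Lambda\setminus\Lambda'$ empty. Also, $Z^z_\Lambda\le e^{(z_++z_--2)|\Lambda\setminus\Lambda'|}Z^z_{\Lambda'}$. Since $\phi\geq 0$, we get $d\nu_\Lambda/d\mu^z_\Lambda\le e^{(z_++z_-)|\Lambda\setminus\Lambda'|}$, which proves the claim.
\end{proof}

\section{The Result}

\subsection{The models}

Throughout, $d\ge2$. The jump kernel $a$ in \eqref{L} is an even, strictly positive probability density with
\begin{equation}\label{a}
\int_{\R^d}|\xi|^{2d}a(\xi)\,d\xi<\infty .
\end{equation}
We need to approximate the process by finite systems, so we construct it anew in Lemma \ref{constr}. Its law at time $t$ is denoted by $\mu_t$.

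Our second model is the Kawasaki dynamics on $\{-1,1\}^{\mathds{Z}^d}$ for the Ising Hamiltonian $H(\sigma)=-\sum_{\langle u,v\rangle}\sigma_u\sigma_v$. Neighbouring spins are exchanged at the rate
\[
\Phi\big(\beta[H(\sigma^{uv})-H(\sigma)]\big),\qquad\text{where } \Phi>0 \text{ and } \Phi(s)=e^{-s}\Phi(-s).
\]
This includes the Metropolis and heat-bath rates. We write $\beta_c$ for the critical inverse temperature and $m^*$ for the spontaneous magnetization. For magnetizations in $[-m^*,m^*]$, the excess free energy of a state is its specific relative entropy with respect to the Gibbs measure in zero field.

\subsection{Formulating the result}

\begin{theorem}\label{main}
There exist $\varrho_*>0$ and $\theta>0$, depending only on $d$ and $\phi$, with the following property. Let $\mu_0\in\Pinv\cap\Pexp$ be ergodic, with $f(\mu_0)<\infty$ and with densities satisfying
\begin{equation}\label{dens}
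\varrho:=\varrho_++\varrho_-\ge\varrho_*,\qquad|\varrho_+-\varrho_-|\le\theta\varrho .
\end{equation}
Set $h(t)=h(\mu_t)$, and define the domain size by
\[
R(t)=\min\{\ell\in\N:\ M_\ell(\mu_t)\le2\theta\varrho\}.
\]
Then $h$ is nonincreasing, and the following is true.
\begin{itemize}
\item[(a)] $R(t)\to\infty$ and $R(t)/\sqrt t\to0$ as $t\to\infty$. Every limit point of $\mu_t$ is a non-ergodic mixture of Gibbs states.
\item[(b)] The bounds \eqref{intro} hold for all large $t$.
\item[(c)] For all $T\ge1$ and $\varepsilon>0$,
\begin{gather}
\int_0^Th(t)^2dt\ge c\,T^{1/3},\qquad h(T)\ge c\,T^{-1/2},\label{c1}\\
\liminf_{T\to\infty}\frac1{\log T}\int_1^T\one\{h(t)\ge\varepsilon t^{-1/3}\}\frac{dt}{t}\ \ge\ \frac23-C\varepsilon^{3/2}.\label{c2}
\end{gather}
\end{itemize}
The constants $c$ and $C$ depend on $d$, $\phi$, $a$ and $\mu_0$.
\end{theorem}

Every Poisson state with densities as in \eqref{dens} satisfies these assumptions.

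\begin{theorem}\label{ising}
Let $d\ge2$ and $\beta>\beta_c$. Start the Kawasaki dynamics of the Ising model from a translation-invariant ergodic state with magnetization in $(-m^*,m^*)$. Then its excess free energy $h(t)$ is nonincreasing and satisfies \eqref{c1} and \eqref{c2}.
\end{theorem}

\subsection{Strategy of the proof and some comments}\label{strategy}

The proof rests on two inequalities. The dynamical one, Proposition \ref{diss}, gives
\begin{equation}\label{I}
|M_\ell(\mu_t)-M_\ell(\mu_s)|\le\frac C\ell\sqrt{(t-s)\,h(s)},\qquad s<t .
\end{equation}
The static one, Corollary \ref{static}, gives for some $m_0>0$ and all large $\ell$
\begin{equation}\label{II}
M_\ell(\mu_t)\ge m_0\big(1-C\ell\,h(t)-C\ell^{1-d}\big).
\end{equation}
By \eqref{II}, a state that is mixed on the scale $\ell$ has excess free energy at least of order $1/\ell$. By \eqref{I}, a state with $h\le C/\ell$ needs a time of order $\ell^3$ to change on this scale.

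The idea of combining an interpolation inequality with a dissipation inequality is due to Kohn and Otto \cite{KO}. Their proof uses that the energy of the Cahn--Hilliard equation controls the area of the interfaces. At positive temperature this is not available, because thermal droplets give the interfaces a positive density even in equilibrium. We work instead with the law of the process, whose relative entropy vanishes on the equilibrium fluctuations. Inequality \eqref{II} then comes from a large deviation estimate of surface order. Inequality \eqref{I} uses the entropy production, as in \cite{GPV}, and the identification of the limit points follows the approach of Holley and Georgii \cite{Holley,Georgii}.

The result is one-sided. We prove no upper bound on $h(t)$, not even that it tends to zero; the growth of the domains in claim (a) is obtained by a separate argument. As in \cite{KO}, the exponent $1/3$ refers to the length $1/h(t)$ and holds on time average. We cannot exclude that the system stalls for a long time and then releases its free energy at once.

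\section{The Evolution of States}

This section uses only that the pair potential is nonnegative, bounded, symmetric, translation invariant and of finite range. It therefore applies also to the one-type model of \cite{KR} with such a potential and with $a$ as above. We fix $\mu_0\in\Pinv\cap\Pexp$ with $f(\mu_0)<\infty$.

\subsection{Constructing the process}

We use a graphical construction in the spirit of Harris, see \cite{Liggett}. Each particle $j$ of the initial configuration receives an independent Poisson process of \emph{attempts} $(t,\xi,w)$ in $\R_+\times\R^d\times[0,1]$, with intensity $dt\,a(\xi)d\xi\,dw$. A \emph{solution} is a family of paths in which a particle moves only at its own attempts. At the attempt $(t,\xi,w)$, a particle at $x$ jumps to $x+\xi$ if and only if $w\le\exp(-E(x+\xi,\gamma_{t-}\setminus x))$.

The \emph{$\Lambda$-system} consists of the particles initially in $\Lambda$. It obeys the same rule, except that jumps out of $\Lambda$ are rejected. Its law at time $t$ is $\mu^\Lambda_t$. For a tame $G$ with $G(\varnothing)=0$ and a finite configuration $\gamma$, set $\overline G(\gamma)=\int_{\R^d}G(\tau_u\gamma)\,du$.

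\begin{lemma}\label{constr}
Almost surely there is exactly one solution. It is a Markov process, and its law $\mu_t$ belongs to $\Pinv\cap\Pexp$ and has the same densities as $\mu_0$.

For bounded $\Delta$, the probability that the solution and the $\Lambda$-system differ in $\Delta$ before time $T$ tends to zero as ${\rm dist}(\Delta,\Lambda^c)\to\infty$, uniformly over the translates of $\Delta$. For $\Lambda=\Lambda_n$ and $G$ as above,
\begin{equation}\label{av}
\lim_{n\to\infty}|\Lambda|^{-1}\mu^\Lambda_t(\overline G)=\mu_t(G),\qquad\text{uniformly in } t\le T .
\end{equation}
\end{lemma}

\begin{proof}
Let $K_j$ be the number of attempts of the particle $j$ before time $T$, and let $S_j$ be the sum of their lengths $|\xi|$. Let $B_j$ be the closed ball of radius $S_j+r$ around its initial position. The particle and all its targets stay in $B_j$. Its attempts can be affected only by particles $k$ with $B_k\cap B_j\neq\varnothing$.

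A \emph{chain} of length $n\ge0$ consists of distinct particles $j_0,\dots,j_n$ and of one attempt of each of $j_0,\dots,j_{n-1}$. We require that $B_{j_0}$ meet $\Delta$, that consecutive balls intersect, and that the times of the attempts decrease. Given the numbers $K_j$ and the vectors $\xi$, these times are independent and uniform, so they decrease with probability $1/n!$. Integrating the positions one by one and using $k^{(n+1)}\le\varkappa^{n+1}$, we bound the expected number of chains of length $n$ by
\[
\frac{C^{n+1}}{n!}\Big(\mathds{E}\big[(1+K_j)(1+S_j)^{2d}\big]\Big)^{n+1}.
\]
The expectation is finite by \eqref{a}. Hence there are almost surely finitely many chains. The union $A$ of the balls of all particles occurring in them is then bounded.

Take two systems, each of which is a solution or a $\Lambda$-system with $\Lambda\supset A$. Suppose that a particle $j_0$ with $B_{j_0}\cap\Delta\ne\varnothing$ has different paths in them. Consider its first attempt with different outcomes. The target lies in $A$. Every particle which can affect this attempt has its ball in $A$, and so is present in both systems. Therefore one such particle $j_1$ had an earlier attempt with different outcomes, and we take the first one. Repeating this step gives particles whose first disagreement times strictly decrease, so they are distinct. We obtain chains of every length, which is impossible.

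Thus the two systems agree in $\Delta$ up to time $T$. This proves uniqueness, existence as the limit of the $\Lambda$-systems, and the approximation. Translation invariance follows from uniqueness.

The position of the particle $j$ at a time $t\le T$ is one of $2^{K_j}$ points, obtained by adding a subset of its vectors $\xi$ to the initial position. These vectors are independent of the initial configuration, and $\mathds{E}\,2^{K_j}=e^T$. Hence the correlation functions of $\mu_t$ and of $\mu^\Lambda_t$ are bounded by $(\varkappa e^T)^n$. The construction can therefore be restarted at any time, which gives the Markov property. The same bound controls the second moments of tame functions, so \eqref{av} follows from the approximation. Taking $G=N^\pm_{\Lambda_1}$ in \eqref{av} shows that the densities are conserved.
\end{proof}

\subsection{The dissipation inequality}

A jump is a triple $(x,y,\eta)$: a particle moves from $x$ to $y$ while the others form the configuration $\eta$. For a state $\nu$, define a measure on such triples by
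\[
\K_\nu(\psi)=\int\sum_{x\in\gamma}\int_{\R^d}a(\xi)\,e^{-E(x+\xi,\gamma\setminus x)}\,\psi(x,x+\xi,\gamma\setminus x)\,d\xi\,\nu(d\gamma).
\]
Let $\K^\Lambda_\nu$ be defined in the same way with the restriction $x+\xi\in\Lambda$. Set $\psi^*(x,y,\eta)=\psi(y,x,\eta)$. We call $\psi$ local if, for some bounded $\Delta$, it vanishes unless $x,y\in\Delta$ and depends on $\eta$ only through $\eta_\Delta$.

\begin{proposition}\label{diss}
The function $t\mapsto f(\mu_t)$ is nonincreasing. For $s<t$, set
\[
\delta_{s,t}=\sqrt{(t-s)\big(f(\mu_s)-f(\mu_t)\big)} .
\]
Then the following holds:
\begin{itemize}
\item[(i)] $|M_\ell(\mu_t)-M_\ell(\mu_s)|\le C\ell^{-1}\delta_{s,t}$ for all $\ell$;
\item[(ii)] $|\mu_t(G)-\mu_s(G)|\le C_G\,\delta_{s,t}$ for each bounded local $G$;
\item[(iii)] $\big|\int_s^t\K_{\mu_v}(\psi-\psi^*)\,dv\big|\le C_\psi\,\delta_{s,t}$ for each bounded local $\psi$.
\end{itemize}
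The constants do not depend on $s$ and $t$.
\end{proposition}

\begin{proof}
By the Markov property we may take $s=0$, as long as the constants depend on the initial state only through its density $\varrho$. Let $\Lambda=\Lambda_n$ and $\mu_\Lambda=\mu^{(1,1)}_\Lambda$. By the Mecke formula and the evenness of $a$, the measure $\K:=\K^\Lambda_{\mu_\Lambda}$ is symmetric in $x$ and $y$. Thus the $\Lambda$-system is reversible.

Let $g_v=d\mu^\Lambda_v/d\mu_\Lambda$, and write $g=g_v(\eta\cup x)$ and $g'=g_v(\eta\cup y)$. The numbers of particles are conserved, and for fixed numbers the rates are bounded. The usual entropy production formula and the inequality $(g-g')\log(g/g')\ge4(\sqrt g-\sqrt{g'})^2$ give
\begin{equation}\label{EP}
2\int_0^t\K\big((\sqrt g-\sqrt{g'})^2\big)dv\le F_\Lambda(\mu_0)-F_\Lambda(\mu^\Lambda_t).
\end{equation}
Here we used that $\Ent(\nu_\Lambda|\mu_\Lambda)-F_\Lambda(\nu)$ does not depend on $\nu$. If $g_0$ is not bounded away from $0$ and $\infty$, then \eqref{EP} follows by truncation and lower semicontinuity.

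Let $\Psi=-\Psi^*$ satisfy $|\Psi(x,x+\xi,\eta)|\le b(\xi)$. Since $\K^\Lambda_{\mu^\Lambda_v}=g\,\K$ and $(\sqrt g+\sqrt{g'})^2\le2(g+g')$, the symmetry of $\K$ yields
\[
|\K^\Lambda_{\mu^\Lambda_v}(\Psi)|=\tfrac12|\K(\Psi(g-g'))|\le\K\big((\sqrt g-\sqrt{g'})^2\big)^{1/2}\,\K^\Lambda_{\mu^\Lambda_v}(\Psi^2)^{1/2}.
\]
Moreover, $\K^\Lambda_{\mu^\Lambda_v}(\Psi^2)\le\varrho|\Lambda|\int b^2a\,d\xi$. Together with \eqref{EP} this gives
\begin{equation}\label{flux}
\frac1{|\Lambda|}\int_0^t|\K^\Lambda_{\mu^\Lambda_v}(\Psi)|\,dv\le\Big(\varrho\int b^2a\,d\xi\Big)^{1/2}\Big(t\,\frac{F_\Lambda(\mu_0)-F_\Lambda(\mu^\Lambda_t)}{|\Lambda|}\Big)^{1/2}.
\end{equation}

We now let $n\to\infty$. By \eqref{f}, $F_\Lambda(\mu_0)\le|\Lambda|f(\mu_0)$. Superadditivity, averaged over the shifts of a grid of mesh $\ell$, gives
\[
F_\Lambda(\mu^\Lambda_t)\ge\ell^{-d}\int_{\{u:\,u+\Lambda_\ell\subset\Lambda\}}F_{u+\Lambda_\ell}(\mu^\Lambda_t)\,du .
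\]
By Lemma \ref{constr}, the marginal of $\mu_t^\Lambda$ in $u+\Lambda_\ell$ is close in total variation to that of $\mu_t$ when $u$ is far from the boundary. By lower semicontinuity, $\liminf_n|\Lambda|^{-1}F_\Lambda(\mu^\Lambda_t)\ge\ell^{-d}F_{\Lambda_\ell}(\mu_t)$ for every $\ell$. So this limit inferior is at least $f(\mu_t)$. Hence $f(\mu_t)\le f(\mu_0)$ by \eqref{EP}, and the upper limit of the last factor in \eqref{flux} is at most $\delta_{0,t}$.

For a tame $G$ with $G(\varnothing)=0$, take $\Psi=\overline G(\eta\cup y)-\overline G(\eta\cup x)$. Then
\[
\mu^\Lambda_t(\overline G)-\mu^\Lambda_0(\overline G)=\int_0^t\K^\Lambda_{\mu^\Lambda_v}(\Psi)\,dv .
\]
If $G=\ell^{-d}|m_{\Lambda_\ell}|$, we may take
\[
b(\xi)=\ell^{-d}\,|\Lambda_\ell\,\triangle\,(\Lambda_\ell+\xi)|\le2\sqrt d\,|\xi|/\ell .
\]
If $G$ is bounded and local, we may take a constant $b$. So (i) and (ii) follow from \eqref{av} and \eqref{flux}.

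For (iii), let $\Psi$ be the integral of all translates of $\psi-\psi^*$. It is bounded and antisymmetric. The integrand defining $\K_\nu(\psi-\psi^*)$ is a tame function of $\gamma$, and the restriction $x+\xi\in\Lambda$ affects only the translates near the boundary. Hence $|\Lambda|^{-1}\K^\Lambda_{\mu^\Lambda_v}(\Psi)\to\K_{\mu_v}(\psi-\psi^*)$ by \eqref{av}, and (iii) follows from \eqref{flux}.
\end{proof}

\subsection{The limit points}

\begin{proposition}\label{limit}
Every limit point $\nu$ of $\mu_t$ as $t\to\infty$ has the same densities as $\mu_0$. It is of the form $\nu=\int\nu_z\,P(dz)$, where $P$ is a probability measure on $[0,\infty)^2$ and $\nu_z\in\Pinv$ is a Gibbs state with activities $z$.
\end{proposition}

\begin{proof}
Let $\mu_{t_k}\to\nu$. The densities converge because $N^\pm_{\Lambda_1}$ is tame. Since $f(\mu_t)$ decreases to a finite limit, $\sup_{v\le1}\delta_{t,t+v}\to0$. By Proposition \ref{diss}(ii) and uniform integrability, $\mu_{t_k+v}(G)\to\nu(G)$ for each tame $G$, uniformly in $v\in[0,1]$. By (iii), $\K_\nu(\psi)=\K_\nu(\psi^*)$ for all bounded local $\psi$. So the measure $\K_\nu$ is symmetric.

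We may divide $\K_\nu$ by the even positive function $a$. Thus, for each type $\sigma$ and all measurable $\chi\ge0$,
\[
\nu\Big(\sum_{x\in\gamma}^\sigma\int^\sigma e^{-E(y,\gamma\setminus x)}\chi(x,y,\gamma\setminus x)\,dy\Big)
=\nu\Big(\sum_{y\in\gamma}^\sigma\int^\sigma e^{-E(x,\gamma\setminus y)}\chi(x,y,\gamma\setminus y)\,dx\Big).
\]
Take $\chi=n^{-d}\one\{y\in\Lambda_n\}\psi(x,\eta)$, where $\psi\ge0$ is bounded, vanishes unless $x\in\Delta$, and depends only on $x$ and $\eta_\Delta$. Define
\[
\rho_\sigma(\gamma)=\limsup_{n}n^{-d}N^\sigma_{\Lambda_n}(\gamma),\qquad
q_\sigma(\gamma)=\limsup_{n}n^{-d}\int^\sigma_{\Lambda_n}e^{-E(y,\gamma)}dy .
\]
These functions do not change when one particle is added or removed. By the ergodic theorem they are limits, almost surely and in $L^1(\nu)$. They are almost surely translation invariant, with $\rho_\sigma<\infty$ and $q_\sigma>0$.

On the left-hand side above, removing $x$ changes the integrand in $y$ only on a ball of radius $r$. On the right-hand side, removing $y$ has no effect unless $y$ lies within distance $r$ of $\Delta$. Letting $n\to\infty$, we obtain
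\[
\nu\Big(q_\sigma\sum_{x\in\gamma}^\sigma\psi(x,\gamma\setminus x)\Big)=\nu\Big(\rho_\sigma\int^\sigma e^{-E(x,\gamma)}\psi(x,\gamma)\,dx\Big).
\]
By the monotone class theorem, this holds for all measurable $\psi\ge0$.

Set $z_\sigma(\gamma)=\rho_\sigma/q_\sigma$, and multiply $\psi(x,\eta)$ by $w(z(\eta))/q_\sigma(\eta)$ with an arbitrary measurable $w\geq 0$. It follows that, for almost every $z$, the conditional law $\nu_z$ of $\gamma$ given $z(\gamma)=z$ satisfies \eqref{GNZ}. It is translation invariant because $z(\gamma)$ is.
\end{proof}

\section{The Cost of Mixing}

In this section $\Lambda$ is a finite union of cells. We write $\bar z=\max(z_+,z_-)$ and assume, by symmetry, that $\bar z=z_+>0$.

\subsection{The random-cluster representation}

We use the representation of Georgii and H\"aggstr\"om \cite{GH}, together with their argument for Lemma \ref{dom}. Sample a configuration from $\mu^z_\Lambda$, and let $\omega$ be the set of its positions. Independently for each pair of particles of equal type, at $u$ and $v$, open an edge with probability $p_{uv}=1-e^{-\phi(u-v)}$. Given $\omega$, the resulting graph has the weight
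\[
\prod_{\rm open}p_{uv}\prod_{\rm closed}(1-p_{uv})\prod_{{\rm clusters}\ \mathcal{C}}\big(z_+^{|\mathcal{C}|}+z_-^{|\mathcal{C}|}\big).
\]
Given the graph, the clusters receive their types independently, each being $+$ with probability at least $1/2$.

We have $(z_+^i+z_-^i)(z_+^j+z_-^j)\le2(z_+^{i+j}+z_-^{i+j})$. Hence an edge is open with probability at least $p_{uv}/(2-p_{uv})$, whatever the state of the other edges. By \eqref{phi}, we obtain the following property.
\begin{itemize}
\item[(D)] Given $\omega$, the edges between points in the same cell or in cells sharing a face dominate independent edges, each open with probability $p_0=(1-e^{-\phi_0})/(1+e^{-\phi_0})$.
\end{itemize}
Let $c_n$ be the probability that the random graph on $n$ vertices with edge probability $p_0$ is connected, with $c_0=1$. Then $c_n>0$ and $c_n\to1$, so $c_*=\inf_nc_n>0$.

\begin{lemma}\label{dom}
There is $\lambda\in(0,1]$, depending only on $d$ and $\phi$, such that $\omega$ dominates the Poisson process in $\Lambda$ with intensity $\lambda\bar z$, and is dominated by the one with intensity $2\bar z$.
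\end{lemma}

\begin{proof}
The Papangelou intensity of $\omega$ at $u$ is $\sum_\sigma z_\sigma\,\mathds{E}[e^{-E((u,\sigma),\gamma)}\,|\,\omega]$. It is at most $2\bar z$. It is at least $\bar z$ times the conditional probability that all particles within distance $r$ of $u$ have type $+$. These particles lie in at most $k_0=k_0(d,r)$ cells. By (D), the points of each of these cells are connected with probability at least $c_*^{k_0}$. They are then all of type $+$ with probability at least $2^{-k_0}$. So the intensity is at least $\lambda\bar z$ with $\lambda=(c_*/2)^{k_0}$. An ordering of Papangelou intensities of this kind implies stochastic domination \cite[Theorem 1.1]{GK}.
\end{proof}

\subsection{The surface-order estimate}

We need the following result of Deuschel and Pisztora.

\begin{proposition}[{\cite[Theorem 1.1]{DP}}]\label{DP}
For $d\ge2$ and $\delta>0$, there exist $p_1<1$ and $c_1\in(0,1]$ with the following property. For Bernoulli site percolation with parameter $p_1$ in a cube of $\ell^d$ sites, and all large $\ell$, the probability that no open cluster has at least $(1-\delta)\ell^d$ sites is at most $e^{-c_1\ell^{d-1}}$.
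\end{proposition}

Set $\kappa=\lambda/4$. Call a cube $Q$ of side $\ell$ \emph{mixed} if $|m_Q|<\kappa\bar z\ell^d$.

\begin{proposition}\label{surface}
There exist $z_*$, $c$ and $\ell_*$, depending only on $d$ and $\phi$, such that the following holds for $\bar z\ge z_*$ and $\ell\ge\ell_*$. If $\Lambda$ is the disjoint union of cubes $Q_1,\dots,Q_k$ of side $\ell$, each a union of cells, then
\begin{equation}\label{exp}
\mu^z_\Lambda\Big(\exp\Big(c\,\ell^{d-1}\sum_{i=1}^k\one\{Q_i\ \text{\rm is mixed}\}\Big)\Big)\le2^k .
\end{equation}
\end{proposition}

\begin{proof}
Call a cell \emph{full} if it contains at least $\lambda\bar z/2$ points. Call a full cell \emph{good} if
\begin{itemize}
\item its points are connected by open edges inside the cell, and
\item it is joined by an open edge to each full cell among its $d$ neighbours in the positive coordinate directions.
\end{itemize}
Two good cells sharing a face belong to one cluster, so all their particles have the same type.

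Given $\omega$, the events that different full cells are good are increasing and involve disjoint sets of edges. For the independent edges in (D), their probabilities tend to one as $\bar z\to\infty$, uniformly in $\omega$. By Lemma \ref{dom}, the full cells dominate a Bernoulli percolation whose parameter also tends to one. Take $\delta=\lambda/64$ in Proposition \ref{DP}. For $\bar z\ge z_*$ with $z_*$ large, the good cells then dominate Bernoulli percolation with parameter $p_1$.

Let $A_i$ be the event that $Q_i$ contains no connected set of at least $(1-\delta)\ell^d$ good cells. It is decreasing in the set of good cells in $Q_i$. For the Bernoulli percolation, the events $A_i$ are independent and have probability at most $e^{-c_1\ell^{d-1}}$.

Let $B_i$ be the event that some set of at most $\delta\ell^d$ cells in $Q_i$ contains more than $\lambda\bar z\ell^d/8$ points. It is increasing in $\omega$. For the Poisson process with intensity $2\bar z$, the events $B_i$ are independent. By the Chernoff bound, their probability is at most
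\[
2^{\ell^d}\exp\big(2(e-1)\delta\bar z\ell^d-\lambda\bar z\ell^d/8\big)\le2^{\ell^d}e^{-\lambda\bar z\ell^d/16}\le e^{-\ell^d},
\]
provided that $\lambda z_*\ge32$.

If neither $A_i$ nor $B_i$ occurs, then
\[
|m_{Q_i}|\ge(1-\delta)\tfrac12\lambda\bar z\ell^d-\tfrac18\lambda\bar z\ell^d\ge\kappa\bar z\ell^d .
\]
So the indicator in \eqref{exp} is at most $\one_{A_i}+\one_{B_i}$. Take $c=c_1/2$. By the Cauchy--Schwarz inequality and the two dominations, the left-hand side of \eqref{exp} is at most $(1+e^{2c\ell^{d-1}}e^{-c_1\ell^{d-1}})^k=2^k$.
\end{proof}

\begin{corollary}\label{static}
Let $\bar z\ge z_*$, $\ell\ge\ell_*$ and $\nu\in\Pinv$. Then
\begin{equation}\label{stat}
M_\ell(\nu)\ge\kappa\bar z\big(1-C\ell\,h_z(\nu)-C\ell^{1-d}\big),
\end{equation}
where $C$ depends only on $d$ and $\phi$. If $\nu$ is a Gibbs state with activities $z$, then $M_\infty(\nu)\ge\kappa\bar z$.
\end{corollary}

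\begin{proof}
Tile $\Lambda=\Lambda_{n\ell}$ by $n^d$ cubes. The entropy inequality, \eqref{exp} and translation invariance give
\[
c\,\ell^{d-1}n^d\,\nu(\Lambda_\ell\text{ is mixed})\le\Ent(\nu_\Lambda|\mu^z_\Lambda)+n^d\log2 .
\]
Dividing by $n^d$ and letting $n\to\infty$, we get $\nu(\Lambda_\ell\text{ is mixed})\le C\ell\,h_z(\nu)+C\ell^{1-d}$. This implies \eqref{stat}. For the last claim, use Lemma \ref{hzero} and let $\ell\to\infty$.
\end{proof}

\subsection{The equilibrium free energy}

We now fix the constants of Theorem \ref{main}:
\begin{equation}\label{const}
\theta=\kappa/8,\qquad\varrho_*=8z_* .
\end{equation}
The next lemma shows that the densities in \eqref{dens} lie in the coexistence region.

\begin{lemma}\label{activity}
If $\varrho_\pm$ satisfy \eqref{dens}, then there is $\zeta\ge\varrho/2$ such that $h(\nu)=h_{(\zeta,\zeta)}(\nu)$ for all $\nu\in\Pinv$ with these densities.
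\end{lemma}

\begin{proof}
By \eqref{hz}, it suffices to find $\zeta\ge\varrho/2$ with
\begin{equation}\label{feq}
f_{\rm eq}(\varrho_+,\varrho_-)\le\varrho\log\zeta-p(\zeta,\zeta).
\end{equation}
Let $V_\ell=(\ell+r)^d$. Choose $\zeta_\ell$ so that $\mu=\mu^{(\zeta_\ell,\zeta_\ell)}_{\Lambda_\ell}$ has the mean particle number $\varrho V_\ell$. By continuity and Lemma \ref{dom} this is possible, and $\varrho/2\le\zeta_\ell\le C$.

By \eqref{exp} with $k=1$, we have $\mu(|m_{\Lambda_\ell}|)\ge\kappa\zeta_\ell\ell^d(1-o(1))$. Since $\kappa\zeta_\ell\ge4\theta\varrho$, this exceeds $|\varrho_+-\varrho_-|V_\ell$ for large $\ell$. Let $\mu^\pm$ be the law of a sample from $\mu$ in which all types are reversed if $\pm m_{\Lambda_\ell}<0$. The measure $\mu$ is invariant under this reversal, so $d\mu^\pm/d\mu\le2$. A suitable convex combination $\tilde\mu$ of $\mu^+$ and $\mu^-$ has the mean particle numbers $\varrho_\pm V_\ell$. It satisfies
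\[
F_{\Lambda_\ell}(\tilde\mu)\le\log2+\varrho V_\ell\log\zeta_\ell-\ell^d\,p(\zeta_\ell,\zeta_\ell).
\]

Place independent samples from $\tilde\mu$ in the cubes $\Lambda_\ell+(\ell+r)k$, $k\in\mathds{Z}^d$, and shift the result by a uniform vector in $[0,\ell+r)^d$. This gives a state in $\Pinv$ with the densities $\varrho_\pm$. Different cubes do not interact, and the empty corridor contributes the entropy $2(V_\ell-\ell^d)$ per period. By convexity, the free energy of this state is at most
\[
\varrho\log\zeta_\ell-p(\zeta_\ell,\zeta_\ell)+O(1/\ell).
\]
Any limit point $\zeta$ of $\zeta_\ell$ therefore satisfies \eqref{feq}.
\end{proof}

\section{The Coarsening Bound}

\subsection{Combining the two inequalities}

The following lemma serves for both models. It is a variant of the differential inequality argument of \cite{KO}. Set
\[
\mathcal{L}(t)=1+\int_0^t\sqrt{h(s)/s}\,ds .
\]

\begin{lemma}\label{ode}
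Let $h:[0,\infty)\to[0,\infty)$ be nonincreasing. Suppose that \eqref{I} and \eqref{II} hold for all large $\ell$, and that $\limsup_\ell M_\ell(\mu_0)<m_1<m_0$. Then, for a sufficiently large $\ell_0$, the function
\[
\widehat R(t)=\min\{\ell\ge\ell_0:\ M_\ell(\mu_t)\le m_1\}
\]
satisfies $c/h(t)\le\widehat R(t)\le C\mathcal{L}(t)$ for all $t\ge0$. Moreover, \eqref{c1} and \eqref{c2} hold.
\end{lemma}

\begin{proof}
Choose $\epsilon_0>0$ and $\ell_0$ so that, for $\ell\ge\ell_0$, both inequalities hold and
\[
M_\ell(\mu_0)\le m_1-\epsilon_0,\qquad m_0(1-C\ell^{1-d})\ge m_1+\epsilon_0 .
\]
Apply \eqref{I} on the intervals $[t_k,2t_k]$, where $t_k=2^{-k}t$ and $k\ge1$. Since $h$ is nonincreasing,
\[
\sqrt{t_kh(t_k)}\le2\int_{t_k/2}^{t_k}\sqrt{h(s)/s}\,ds .
\]
Summing over $k$ gives $M_\ell(\mu_t)\le m_1-\epsilon_0+C\mathcal{L}(t)/\ell$. Hence $\widehat R(t)\le C\mathcal{L}(t)$. By \eqref{II} with $\ell=\widehat R(t)$, we have $\epsilon_0\le C\widehat R(t)h(t)$. This proves the first claim, and it gives, for some $c_0>0$,
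\begin{equation}\label{star}
h(t)\,\mathcal{L}(t)\ge c_0\qquad\text{for all } t\ge0 .
\end{equation}

Since $\mathcal{L}(T)\le1+2\sqrt{h(0)T}$, the second bound in \eqref{c1} follows. For the first, let $Y=\int_0^Th^2dt$ with $T\ge1$. Then $YT\ge h(1)^2>0$, and H\"older's inequality gives
\[
\mathcal{L}(T)\le1+3^{3/4}(YT)^{1/4}\le C(YT)^{1/4}.
\]
By monotonicity and \eqref{star}, $Y\ge Th(T)^2\ge cT(YT)^{-1/2}$. Thus $Y\ge cT^{1/3}$.

It remains to prove \eqref{c2}. By monotonicity, $\mathcal{L}(t)\ge2\sqrt{th(t)}$. Together with \eqref{star}, this gives $\mathcal{L}(t)^3\ge4c_0t$. For almost every $t$,
\[
\frac{t\mathcal{L}'(t)}{\mathcal{L}(t)}=\frac{\sqrt{th(t)}}{\mathcal{L}(t)}\le\min\Big\{\frac12,\ \frac{t^{1/2}h(t)^{3/2}}{c_0}\Big\}.
\]
If $h(t)<\varepsilon t^{-1/3}$, the right-hand side is at most $\varepsilon^{3/2}/c_0$. Integrating against $dt/t$ over $[1,T]$, we obtain
\[
\frac13\log T-C\le\log\frac{\mathcal{L}(T)}{\mathcal{L}(1)}\le\frac12\int_1^T\one\{h(t)\ge\varepsilon t^{-1/3}\}\frac{dt}t+\frac{\varepsilon^{3/2}}{c_0}\log T .
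\]
This implies \eqref{c2}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

The densities are conserved, so $h(t)-f(\mu_t)$ is constant. By Proposition \ref{diss}, $h$ is nonincreasing.

We begin with claim (a). Let $\nu=\int\nu_z\,P(dz)$ be a limit point, as in Proposition \ref{limit}. Since $\varrho_\pm(\nu_z)\le z_\pm$, we have $\int\bar z\,dP\ge\varrho/2$. By \eqref{Minf}, Corollary \ref{static} and \eqref{const}, for every $\ell$,
\[
M_\ell(\nu)\ge\kappa\int\bar z\,\one\{\bar z\ge z_*\}\,dP\ge\kappa(\varrho/2-z_*)\ge3\theta\varrho .
\]
This exceeds $|\varrho_+-\varrho_-|$, so $\nu$ is not ergodic by \eqref{Minf}. Every sequence of times tending to infinity has a subsequence along which $\mu_t$ converges. Hence $\liminf_tM_\ell(\mu_t)\ge3\theta\varrho$ for every $\ell$, which means that $R(t)\to\infty$.

Next, fix $\varepsilon>0$ and let $\ell=\lceil\varepsilon\sqrt t\,\rceil$. Apply Proposition \ref{diss}(i) on $[0,s]$ and on $[s,t]$. With \eqref{Minf} and the ergodicity of $\mu_0$, this gives
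\[
\limsup_{t\to\infty}M_\ell(\mu_t)\le\theta\varrho+\frac C\varepsilon\Big(h(s)-\inf_{v\ge0}h(v)\Big)^{1/2}.
\]
For large $s$ the right-hand side is less than $2\theta\varrho$. Thus $R(t)\le\lceil\varepsilon\sqrt t\,\rceil$ for all large $t$, and (a) is proved.

We turn to claims (b) and (c). Inequality \eqref{I} follows from Proposition \ref{diss}(i) and $h(t)\ge0$. Inequality \eqref{II} holds with $m_0=4\theta\varrho$ by Corollary \ref{static} and Lemma \ref{activity}, because $\zeta\ge\varrho/2\ge z_*$ and $\kappa\zeta\ge4\theta\varrho$. Also, $\lim_\ell M_\ell(\mu_0)\le\theta\varrho$. So Lemma \ref{ode} applies with $m_1=2\theta\varrho$, which proves (c). By (a), $R(t)=\widehat R(t)$ for all large $t$, which proves (b). \hfill$\square$

\subsection{Proof of Theorem \ref{ising}}

Cubes are now subsets of $\mathds{Z}^d$. We set $m_\Lambda=\sum_{u\in\Lambda}\sigma_u$ and define $M_\ell$ as before. Let $\pi_\Lambda$ be the uniform measure, and let $U=\beta\sum(1-\sigma_u\sigma_v)$, where the sum runs over the edges inside $\Lambda$. Then $F_\Lambda$ has all the properties used above. Let $\mu_\Lambda$ be the Ising measure in $\Lambda$ with free boundary conditions and zero field. Then $h(t)$ is the limit of $|\Lambda|^{-1}\Ent(\mu_{t,\Lambda}|\mu_\Lambda)$, and it differs from $f(\mu_t)$ by a constant.

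\smallskip
\emph{The dynamical inequality.} In the $\Lambda$-system, spins are exchanged along the edges inside $\Lambda$, with rates computed from the free Hamiltonian. This system is reversible for $\mu_\Lambda$. The rates are bounded and of finite range, so the approximation in Lemma \ref{constr} holds by the usual graphical construction \cite{Liggett}. The total jump rate is at most $C|\Lambda|$. One exchange changes $\ell^{-d}\sum_u|m_{\Lambda\cap(u+\Lambda_\ell)}|$ by at most $4/\ell$. The proof of Proposition \ref{diss}(i), with sums over translations in place of integrals, now shows that $h$ is nonincreasing and that \eqref{I} holds.

\smallskip
\emph{The static inequality.} We use the following known estimate for the random-cluster model with $q=2$ and $p=1-e^{-2\beta}$, where $\beta>\beta_c$. For each $\varepsilon>0$ there exist $K$ and $c>0$ such that, for all large $\ell$ and every boundary condition on a cube of side $\ell$, the following event has probability at least $1-e^{-c\ell^{d-1}}$:
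\begin{itemize}
\item the largest cluster in the cube has at least $(m^*-\varepsilon)\ell^d$ sites, and
\item the other clusters of diameter greater than $K$ have at most $\varepsilon\ell^d$ sites in total.
\end{itemize}
For $d\ge3$ this is Pisztora's theorem \cite[Theorem 1.2]{Pisztora}, whose assumptions hold for all $\beta>\beta_c$ by the results of Bodineau \cite{Bod1,Bod2}. For $d=2$ it is proved in \cite{CM}.

Tile $\Lambda$ by cubes $Q_1,\dots,Q_k$ of side $\ell$, and couple $\mu_\Lambda$ with the random-cluster model. Let $A_i$ be the event that the above fails for the edges inside $Q_i$. Given all other edges, it has probability at most $e^{-c\ell^{d-1}}$.

Let $S_i$ be the sum of the spins over the clusters in $Q_i$ which have diameter at most $K$ and do not touch its boundary. These are clusters of the whole configuration. Given the edges, they receive independent symmetric signs. The events $B_i=\{|S_i|>\varepsilon\ell^d\}$ are therefore conditionally independent. By Hoeffding's inequality, their probability is at most $2\exp(-\varepsilon^2\ell^d/2(K+1)^d)$.

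For large $\ell$, the clusters of diameter at most $K$ which touch the boundary of $Q_i$ have at most $\varepsilon\ell^d$ sites. So outside $A_i\cup B_i$ we have $|m_{Q_i}|\ge(m^*-4\varepsilon)\ell^d$. Call $Q_i$ mixed if this inequality fails. Successive conditioning and the Cauchy--Schwarz inequality then give \eqref{exp} for $\mu_\Lambda$. The proof of Corollary \ref{static} yields \eqref{II} with $m_0=m^*-4\varepsilon$.

\smallskip
Let $b$ be the magnetization of $\mu_0$. By ergodicity, $M_\ell(\mu_0)\to|b|<m^*$. Choose $\varepsilon$ and $m_1$ with $|b|<m_1<m^*-4\varepsilon$. Lemma \ref{ode} then completes the proof. \hfill$\square$

\end{document}
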